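\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\csm}{c_{SM}}
\newcommand{\csmt}{c_{SM}^T}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\Inv}{Inv}

\title[Equivariant Chern classes of Schubert cells]{Positivity of equivariant Chern classes of Schubert cells and the Fomin-Kirillov algebra}
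\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that each Schubert coefficient of the equivariant Chern-Schwartz-MacPherson class of a Schubert cell is the multidegree of an irreducible cone in the Borel subalgebra. This proves the equivariant positivity conjecture of Aluffi and Mihalcea, in a sharper form and for the flag varieties of all Kac-Moody groups. We also show that the Fomin-Kirillov nonnegativity conjecture, from which Lee had derived the nonequivariant type A case, is false for every $n\geq 10$.
\end{abstract}
\maketitle

\section{Introduction}

MacPherson \cite{Mac74} attached a homology class to every constructible function on a complex variety. His construction commutes with proper pushforward, and it gives the total Chern class of the tangent bundle when applied to the constant function $1$ on a smooth variety. The class attached to the indicator function of a subset is called the Chern-Schwartz-MacPherson (CSM) class of the subset. Ohmoto \cite{Ohm06} extended the theory to varieties with a group action.

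For a Schubert cell $X(w)^\circ$ in a flag variety $G/P$ with maximal torus $T$, write the ordinary and equivariant CSM classes in the Schubert basis as
$$\csm(X(w)^\circ)=\sum_{v\leq w} c(w;v)[X(v)],\qquad \csmt(X(w)^\circ)=\sum_{v\leq w} c_T(w;v)[X(v)]_T .$$
For $G$ of finite type, Aluffi and Mihalcea \cite{AM16} conjectured that $c(w;v)>0$ for $v\leq w$, and that $c_T(w;v)$ has nonnegative coefficients as a polynomial in the simple roots. Huh \cite{Huh16} had proved nonequivariant positivity for Grassmannians. Lee \cite[Theorem 1.1]{Lee16} proved it in type A, assuming the nonnegativity conjecture of Fomin and Kirillov \cite{FK99}. Aluffi, Mihalcea, Sch\"urmann and Su \cite{AMSS23} then proved $c(w;v)\geq 0$ unconditionally in all finite types, using characteristic cycles of Verma modules. The equivariant statement is still listed as a conjecture in \cite{AMSS22}, and to our knowledge it has remained open.

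Our first main theorem proves the equivariant conjecture, sharpens it in two ways, and removes the restriction to finite type.

\begin{thm}\label{main1}
Let $G$ be a Kac-Moody group, for instance a complex simple Lie group. Let $P$ be a standard parabolic subgroup and let $v,y,w\in W^P$.
\begin{enumerate}
\item If $v\leq w$, then $c_T(w;v)$ is a nonempty sum of products
$$(1+\beta_1)(1+\beta_2)\cdots(1+\beta_{\ell(v)}),$$
where the $\beta_i$ are positive roots and no root $\beta$ occurs in a product more than $\dim\fg_\beta$ times. In particular, $c_T(w;v)$ has nonnegative coefficients in the simple roots, and $c(w;v)>0$.
\item If $y\leq w$, then $c_T(w;v)-c_T(y;v)$ has nonnegative coefficients in the simple roots.
\end{enumerate}
\end{thm}

Lee \cite[Theorem 1.2]{Lee16} expressed $c_T(w;v)$ as a sum of structure constants of a Bott-Samelson variety, and these constants can be negative. We use a different description, in which no cancellation occurs.

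\begin{thm}\label{main2}
For $v\leq w$, the homogenization of $c_T(w;v)$ is the multidegree of an explicit irreducible cone of codimension $\ell(v)$ in a solvable Lie algebra (see Theorem \ref{mdeg}).
\end{thm}

The proof starts from Huh's method \cite{Huh16}, which studies the zeros of the logarithmic vector fields that the Borel subalgebra induces on a resolution of $X(w)$. That method, and its recent extension by Liu, Sheshmani and Yau \cite{LSY26}, requires a resolution with finitely many Borel orbits. We count dimensions only after pushing forward to $X(w)$, where the number of orbits is always finite. As a by-product, their theorem on irreducible representatives of CSM classes extends to all Schubert cells (Corollary \ref{irred}).

Deducing positivity from a multidegree is an idea of Knutson and Miller \cite{KM05}. In type A, Knutson and Zinn-Justin \cite{KZ24} related CSM classes of matrix Schubert cells to the classes of lower-upper varieties. Our specialization from regular to nilpotent elements is parallel to the construction of stable envelopes by Maulik and Okounkov \cite{MO19}.

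The last main theorem concerns the hypothesis of Lee's theorem. Fomin and Kirillov conjectured that every Schubert polynomial, evaluated at the Dunkl elements of their algebra $FK_n$, is a nonnegative combination of monomials. This is known for elementary and complete symmetric polynomials \cite{Pos99}, and for hooks and some related shapes \cite{MPP14}. It fails in general.

\begin{thm}\label{main3}
Let $n\geq 10$ and $v=1\,6\,7\,2\,3\,8\,9\,4\,5\,10\cdots n\in S_n$. Then $\fS_v(\theta)\in FK_n$ is not a nonnegative linear combination of monomials in the generators $[ij]$, $i<j$.
\end{thm}

The paper is organized as follows. Sections 2 and 3 review CSM classes and the Fomin-Kirillov algebra. Section 4 gives the precise form of Theorem \ref{main2} and deduces Theorem \ref{main1}(1). Section 5 proves Theorem \ref{main2}, and Section 6 proves Theorem \ref{main1}(2). Section 7, which uses only Section 3, proves Theorem \ref{main3}. Section 8 records what remains open.

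\section{CSM classes for Schubert cells in Kac-Moody flag varieties}

We follow \cite{Kum02} for Kac-Moody groups. Let $T\subset B\subset P\subset G$ be the standard torus, the Borel subgroup and a standard parabolic subgroup, and let $B^-$ be the opposite Borel subgroup. Let $\fh$ be the Lie algebra of $T$, let $\alpha_1,\ldots,\alpha_r\in\fh^*$ be the simple roots, and let $\fg_\beta$ be the root spaces. Let $W^P$ be the set of minimal coset representatives in the Weyl group. For $w\in W^P$ put
$$X(w)^\circ=BwP/P,\qquad \Omega(w)^\circ=B^-wP/P,$$
$$X(w)=\bigsqcup_{z\leq w}X(z)^\circ,\qquad \Omega(w)=\bigsqcup_{z\geq w}\Omega(z)^\circ .$$
Then $X(w)$ is an irreducible projective variety of dimension $\ell(w)$. Let $\Inv(w)=\{\beta>0\mid w^{-1}\beta<0\}$, and let $U_w\subset B$ be the unipotent group with Lie algebra $\bigoplus_{\beta\in\Inv(w)}\fg_\beta$. We use three standard facts \cite[Sections 7.1 and 7.3]{Kum02}.
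\begin{enumerate}
\item[(F1)] The group $U_w$ acts simply transitively on $X(w)^\circ$. As a $T$-variety, $X(w)^\circ$ is the vector space $\bigoplus_{\beta\in\Inv(w)}\fg_\beta$.
\item[(F2)] The set $\Omega(v)\cap X(w)$ is closed in $X(w)$, and it is nonempty if and only if $v\leq w$.
\item[(F3)] For $v\leq w$, the action map $U_v\times(\Omega(v)^\circ\cap X(w))\to X(w)$ is an open embedding.
\end{enumerate}
By (F3), the variety $R(v,w)=\Omega(v)^\circ\cap X(w)^\circ$ is irreducible of dimension $\ell(w)-\ell(v)$ whenever $v\leq w$.

We work in equivariant Chow groups \cite{EG98}, which agree with equivariant homology for varieties paved by affine cells. Signs are fixed by requiring that the origin in a line of weight $\chi$ have class $\chi$. Thus $c_T(s_i;s_i)=1+\alpha_i$, as in \cite{Lee16}.

Fix a reduced word $w=s_{i_1}\cdots s_{i_m}$, and let
$$\mu:\Gamma=(P_{i_1}\times_B\cdots\times_BP_{i_m})/B\longrightarrow X(w)$$
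be the Bott-Samelson resolution, where $P_i$ is the $i$-th minimal parabolic subgroup. For $K\subset[m]$, let $\Gamma_K$ be the locus where the $j$-th coordinate lies in $B$ for all $j\notin K$. It is smooth, $B$-stable and of dimension $|K|$, and the classes $[\Gamma_K]$ form a basis of $A^T_*(\Gamma)$. The union $D$ of the divisors $D_j=\Gamma_{[m]\setminus\{j\}}$ has simple normal crossings, and $\Gamma\setminus D=\mu^{-1}(X(w)^\circ)$ maps isomorphically onto $X(w)^\circ$.

The $T$-fixed points $p_K$ of $\Gamma$ are indexed by $K\subset[m]$, and $p_K\in D_j$ if and only if $j\notin K$. If $j$ is the smallest index not in $K$, the normal weight of $D_j$ at $p_K$ is $-s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}$, which lies in $-\Inv(w)$.

Let $E=T_\Gamma(-\log D)$. Inclusion-exclusion over the $\Gamma_K$ shows that the CSM class of $\Gamma\setminus D$ is $c^T(T_\Gamma)/\prod_j(1+[D_j])=c^T(E)$. By functoriality (cf.\ \cite{AM16}),
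$$\csmt(X(w)^\circ)=\mu_*(c^T(E)\cap[\Gamma]).$$
Introduce a variable $\hbar$ and define $c_\hbar(w;v)$ by
\begin{equation}\label{chbar}
\mu_*\Big(\sum_{k=0}^m\hbar^{m-k}c_k^T(E)\cap[\Gamma]\Big)=\sum_{v\leq w}c_\hbar(w;v)[X(v)]_T .
\end{equation}
It is homogeneous of degree $\ell(v)$, and setting $\hbar=1$ gives $c_T(w;v)$.

Finally, suppose that a torus acts on a vector space with a basis of weight vectors of weights $\chi_1,\ldots,\chi_d$. The equivariant class of a stable closed subscheme is a polynomial, called its \emph{multidegree}. Degenerating to a monomial subscheme gives the following.

\begin{lem}[{\cite[Section 1.7]{KM05}}]\label{groebner}
The multidegree of a nonempty stable closed subscheme of pure codimension $k$ is a nonempty sum of products $\chi_{j_1}\cdots\chi_{j_k}$ with $j_1<\cdots<j_k$. A product may occur more than once.
\end{lem}

\section{Fomin-Kirillov algebra}

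\begin{definition}[\cite{FK99}]
The algebra $FK_n$ is generated over $\QQ$ by elements $[ij]=-[ji]$, for $i\neq j$ in $\{1,\ldots,n\}$, subject to
$$[ij]^2=0,\qquad [ij][kl]=[kl][ij],\qquad [ij][jk]+[jk][ki]+[ki][ij]=0$$
for distinct $i,j,k,l$. A \emph{monomial} is a product of generators $[ij]$ with $i<j$.
\end{definition}

The Dunkl elements $\theta_i=\sum_{j\neq i}[ij]$ commute with each other, so a Schubert polynomial $\fS_v$ can be evaluated at them.

\begin{conj}[Nonnegativity conjecture \cite{FK99}]\label{fkconj}
For every $v\in S_n$, the element $\fS_v(\theta)$ is a nonnegative linear combination of monomials.
\end{conj}

Besides its usual grading, $FK_n$ is graded by $S_n$, where the degree of $[ij]$ is the transposition $s_{ij}$. We write $\pi_m$ for the $S_n$-degree of a homogeneous element $m$. For each set partition $\{C_1,\ldots,C_k\}$ of $\{1,\ldots,n\}$, the relations show that there is a homomorphism
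\begin{equation}\label{restrict}
FK_n\longrightarrow FK_{|C_1|}\otimes\cdots\otimes FK_{|C_k|}.
\end{equation}
It kills $[ij]$ when $i$ and $j$ lie in different parts, and it renumbers each part in increasing order.

We need two right actions on $\QQ[S_n]$: the \emph{Bruhat action} of \cite{FK99}, in the dual form used in \cite{Lee16}, and the \emph{extended Bruhat action} of \cite[Section 3]{Lee16}. For $i<j$ they are given by
$$w\cdot[ij]=\begin{cases}ws_{ij}&\text{if }\ell(ws_{ij})=\ell(w)-1,\\0&\text{otherwise,}\end{cases}
\qquad
w*[ij]=\begin{cases}ws_{ij}&\text{if }w(i)>w(j),\\0&\text{otherwise.}\end{cases}$$
Let $F_\bullet$ be the tautological flag on the variety of complete flags in $\CC^n$, and put $x_i=-c_1(F_i/F_{i-1})$. Monk's rule says that $\theta_i$ acts in the Bruhat action as the cap product with $x_i$ acts on the classes $[X(w)]$. Hence for every polynomial $f$,
\begin{equation}\label{monk}
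\text{the coefficient of the identity in }w\cdot f(\theta)\text{ is }\int_{X(w)}f(x).
\end{equation}

\section{The multidegree formula and its application}

Fix $w\in W^P$, and a reduced word for each $z\leq w$ in $W^P$. On $X(w)$ and on the corresponding Bott-Samelson varieties, $B$ acts through a finite-dimensional quotient $T\ltimes U$. We may take the Lie algebra of $U$ to be
$$\fn=\bigoplus_{0<\operatorname{ht}\beta\leq N}\fg_\beta$$
for a large $N$. From now on $B$ denotes this quotient. In finite type no quotient is needed.

Choose $\rho^\vee\in\fh$ with $\alpha_i(\rho^\vee)=1$ for all $i$. Let $\fa$ be any subspace of $\fh$ containing $\rho^\vee$, and put $\fs=\fa\oplus\fn$. The group $B$ acts on $\fs$ by the adjoint action, and $\CC^*$ acts by scaling, with weight $\hbar$. The weights of $\TT=T\times\CC^*$ are then $\hbar$ on $\fa$ and $\hbar+\beta$ on $\fg_\beta$. For $p\in X(w)$, let $\fs_p\subset\fs$ be the subspace of elements whose vector field vanishes at $p$.

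\begin{thm}\label{mdeg}
For $v\leq w$, let
$$C(w,v)=\overline{\bigcup_{p\in R(v,w)}\fs_p}\ \subset\ \fs .$$
Then $C(w,v)$ is an irreducible cone of codimension $\ell(v)$, it is not contained in $\fn$, and its multidegree with respect to $\TT$ is $c_\hbar(w;v)$.
\end{thm}

We postpone the proof to Section 5 and first draw the main consequence.

\begin{proof}[Proof of Theorem \ref{main1}(1)]
Take $\fa=\CC\rho^\vee$, so that $\fn$ is a $\TT$-stable hyperplane in $\fs$. This hyperplane does not contain the irreducible cone $C(w,v)$. So the scheme $C(w,v)\cap\fn$ is nonempty and of pure codimension $\ell(v)$ in $\fn$, and its multidegree in $\fn$ is again $c_\hbar(w;v)$. Apply Lemma \ref{groebner} and set $\hbar=1$.
\end{proof}

Setting the roots equal to zero in Theorem \ref{mdeg} shows that $c(w;v)$ is the degree of $C(w,v)$.

\begin{example}
Let $G=SL_3$, $P=B$, $w=s_1s_2s_1$ and $v=s_1$. Write an element of $\fs=\CC\rho^\vee\oplus\fn$ as
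$$\begin{pmatrix}z&x_{12}&x_{13}\\0&0&x_{23}\\0&0&-z\end{pmatrix}.$$
For $z\neq0$ this matrix fixes exactly one flag in $X(w)^\circ$, and the line of that flag is the eigenline with eigenvalue $-z$. The flag lies in $\Omega(s_1)$ when the first coordinate of the line vanishes. So $C(w,v)$ is the quadric $x_{12}x_{23}=zx_{13}$. Setting $z=0$ gives $c_T(w;v)=(1+\alpha_1)+(1+\alpha_2)$.
\end{example}

\section{Relationship between the CSM classes and isotropy bundles}

Let $d=\dim\fs$. For $z\leq w$, define
$$\cI_z=\{(p,x)\mid p\in X(z)^\circ,\ x\in\fs_p\}\subset X(w)\times\fs .$$
By (F1), $\fn$ surjects onto each tangent space of $X(z)^\circ$. Hence $\cI_z$ is a $B$-stable vector bundle over $X(z)^\circ$, and $\dim\cI_z=d$ for every $z$. The union of the $\cI_z$ is closed in $X(w)\times\fs$.

Extend each root to a linear form on $\fs$ that vanishes on $\fn$. These forms are $B$-invariant. Call $x\in\fs$ \emph{regular} if $\beta(x)\neq0$ for every weight $\beta$ of $T$ on $\fn$. By induction on the height, a regular element is $U$-conjugate to its component in $\fa$. The element $\rho^\vee$ is regular and lies in $\fs_{zP}$ for each $z$, so every $\fs_p$ contains regular elements.

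Since $D$ is $B$-stable, each element of the Lie algebra of $B$ defines a section of $E=T_\Gamma(-\log D)$.

\begin{lem}\label{zeros}
Let $t\in\fh$ satisfy $\beta(t)\neq0$ for all $\beta\in\Inv(w)$. Then the section of $E$ defined by $t$ has exactly one zero, namely the point of $\Gamma\setminus D$ over $wP$.
\end{lem}

\begin{proof}
On $\Gamma\setminus D$ this follows from (F1). The zeros lying in $D$ form a projective $T$-stable set. If this set is nonempty, it contains a fixed point $p_K$. Let $j$ be the smallest index not in $K$, and let $f$ be a local equation of $D_j$ at $p_K$. The pairing of our section with the logarithmic form $df/f$ has the value $\pm\beta(t)$ at $p_K$, where $-\beta$ is the normal weight of $D_j$. Since $\beta\in\Inv(w)$, this value is nonzero, a contradiction.
\end{proof}

\begin{thm}\label{isotropy}
In $A^\TT_*(X(w)\times\fs)$ we have
$$[\overline{\cI_w}]=\sum_{v\leq w}c_\hbar(w;v)\,[X(v)\times\fs].$$
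Moreover, if $(p,x)\in\overline{\cI_w}\setminus\cI_w$, then $x$ is not $B$-conjugate to any $t$ as in Lemma \ref{zeros}. In particular, $x$ is not regular.
\end{thm}

\begin{proof}
Evaluation of logarithmic vector fields is a $\TT$-equivariant section of $E\otimes\CC_\hbar$ on $\Gamma\times\fs$. Let $Z$ be its zero scheme, and let $\zeta\in A^\TT_d(Z)$ be its localized top Chern class \cite[Section 14.1]{Ful98}. The image of $\zeta$ in $A^\TT_d(\Gamma\times\fs)$ is $\sum_k\hbar^{m-k}c^T_k(E)$. By \eqref{chbar}, the pushforward of $\zeta$ to $X(w)\times\fs$ is therefore the right-hand side of the formula.

The dimension of $Z$ may exceed $d$, so we pass to the closed set $Z'=(\mu\times1)(Z)$. It is contained in $\bigcup_z\cI_z$, and its part over $X(w)^\circ$ is $\cI_w$. Every other point $(p,x)$ of $Z'$ comes from a zero lying in $D$. By Lemma \ref{zeros} and $B$-equivariance, such an $x$ is not conjugate to any $t$ as in that lemma. Since $\overline{\cI_w}\subset Z'$, the last assertion of the theorem follows.

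It also follows that for $z<w$, the set $Z'\cap\cI_z$ contains no pair with $x$ regular. It is thus a proper closed subset of $\cI_z$, and has dimension less than $d$. Hence $\dim Z'=d$, and $\overline{\cI_w}$ is the only component of that dimension. So $A^\TT_d(Z')=\mathbb Z\,[\overline{\cI_w}]$, and $\zeta$ pushes forward to a multiple of $[\overline{\cI_w}]$. Over $\Gamma\setminus D$ the bundle map $\fs\to E$ is surjective, so the section is transverse to zero there. The multiple is therefore $1$.
\end{proof}

Next we extract a single Schubert coefficient. Let $q:X(w)\times\fs\to\fs$ be the projection, and identify $A^\TT_*(\fs)$ with the polynomial ring $A_\TT^*(pt)$.

\begin{lem}\label{coefficient}
Let $\cJ\subset X(w)^\circ\times\fs$ be a $B$-stable vector subbundle over $X(w)^\circ$, and let $v\leq w$. Then the coefficient of $[X(v)\times\fs]$ in $[\overline{\cJ}]$ is $q_*\big[\,\overline{\cJ|_{R(v,w)}}\,\big]$.
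\end{lem}

\begin{proof}
Let $f:Y\to X(w)$ be a $B$-equivariant morphism, where $Y$ may be reducible. By (F1), $f$ is a trivial fibration over each cell $X(z)^\circ$. The set $\Omega(v)\cap X(z)^\circ$ is the union of the $R(v',z)$ with $v\leq v'\leq z$, so its dimension is at most $\ell(z)-\ell(v)$. Hence
\begin{equation}\label{proper}
\dim f^{-1}(\Omega(v))\leq\dim Y-\ell(v).
\end{equation}

Put $\Sigma=\mu^{-1}(\Omega(v)^\circ)$. By (F3), the action map identifies $U_v\times\Sigma$ with an open subset of $\Gamma$. So $\Sigma$ is smooth and irreducible of codimension $\ell(v)$, and $R(v,w)$ is dense in it. Let $\Gamma^v$ be the closure of $\Sigma$. By (F2), it lies in $\mu^{-1}(\Omega(v))$.

We claim that for $\xi\in A^T_*(\Gamma)$, the coefficient of $[X(v)]$ in $\mu_*\xi$ is $\int_\Gamma[\Gamma^v]\cdot\xi$. It suffices to take $\xi=[\Gamma_K]$. If $|K|\neq\ell(v)$, the coefficient is zero. So is the integral: for $|K|>\ell(v)$ it has negative degree, and for $|K|<\ell(v)$ the two varieties are disjoint by \eqref{proper}. Now let $|K|=\ell(v)$, and write $\mu(\Gamma_K)=X(z)$, where $\ell(z)\leq\ell(v)$. If $z\neq v$, both sides vanish by (F2). If $z=v$, then $\Gamma_K\cap\Gamma^v$ is the finite fiber $F$ of $\Gamma_K$ over $vP$. In the open set $U_v\times\Sigma$, the two varieties are $U_v\times F$ and $\{1\}\times\Sigma$. They meet transversally, and both sides equal $|F|$. This proves the claim.

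Let $\widetilde\cJ$ be the closure of $\cJ$ in $\Gamma\times\fs$. It maps birationally onto $\overline\cJ$. By the claim, the coefficient we want is the pushforward to $\fs$ of $[\Gamma^v\times\fs]\cdot[\widetilde\cJ]$. Apply \eqref{proper} to $\widetilde\cJ$ and to $\widetilde\cJ\setminus\cJ$. This shows that the intersection is proper and has no component over $D$. Over $\Gamma\setminus D$, the intersection is the restriction of the vector bundle $\cJ$ to $\Gamma^v\setminus D$, with multiplicity one. So the product is the class of the closure of $\cJ|_{R(v,w)}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mdeg}]
By Theorem \ref{isotropy} and Lemma \ref{coefficient},
$$c_\hbar(w;v)=q_*\big[\,\overline{\cI_w|_{R(v,w)}}\,\big].$$
The variety $\cI_w|_{R(v,w)}$ is irreducible of dimension $d-\ell(v)$, and the closure of its image under $q$ is $C(w,v)$. The pairs $(p,x)$ with $x$ regular form a dense open subset of it, so $C(w,v)\not\subset\fn$. By Lemma \ref{zeros}, a regular element has exactly one zero on $X(w)^\circ$. Hence $q$ is injective on this open subset, and so it is birational onto $C(w,v)$.
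\end{proof}

\section{Monotonicity and irreducible representatives}

\begin{proof}[Proof of Theorem \ref{main1}(2)]
The Bruhat order on $W^P$ is graded by length, so we may assume that $\ell(y)=\ell(w)-1$. Then $y=s_\beta w$ for a real root $\beta\in\Inv(w)\setminus\Inv(y)$. Take $\fa=\fh$, and put $\cJ_z=\{(p,x)\in\cI_z\mid\beta(x)=0\}$. This is a $B$-stable vector bundle over $X(z)^\circ$, of total dimension $d-1$.

Let $\Delta_w$ and $\Delta_y$ be the divisors of the function $\beta$ on $\overline{\cI_w}$ and $\overline{\cI_y}$. Their classes are $\hbar[\overline{\cI_w}]$ and $\hbar[\overline{\cI_y}]$. For dimension reasons, each divisor is a nonnegative combination of the $\overline{\cJ_z}$.

We first show that $\Delta_y=\overline{\cJ_y}$. No root in $\Inv(y)$ is proportional to $\beta$, so there is $t\in\fh$ with $\beta(t)=0$ and $\gamma(t)\neq0$ for all $\gamma\in\Inv(y)$. For $z<y$, the point $(zP,t)$ lies in $\cJ_z$. By Theorem \ref{isotropy} applied to $y$, it does not lie in $\overline{\cI_y}$. So only $\overline{\cJ_y}$ occurs in $\Delta_y$. Its multiplicity is one, because $\beta$ is linear on the fibers of $\cI_y$.

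Next we show that $\overline{\cJ_y}$ occurs in $\Delta_w$. Let $p$ tend to $yP$ along the $T$-stable curve $\exp(\fg_\beta)wP/P$. The subspaces $\fs_p$ converge to a hyperplane $H$ of $\fs_{yP}$, and $\{yP\}\times H\subset\overline{\cI_w}$. By Theorem \ref{isotropy}, $H$ contains no regular element, so $H=\fs_{yP}\cap\ker\gamma$ for some root $\gamma$. The space $\fh\cap\ker\beta$ acts trivially on the curve and is therefore contained in $H$. Hence $\gamma$ is proportional to $\beta$, and $H$ is the fiber of $\cJ_y$ at $yP$. By $B$-stability, $\cJ_y\subset\overline{\cI_w}$.

Thus $\hbar([\overline{\cI_w}]-[\overline{\cI_y}])$ is a nonnegative combination of the classes $[\overline{\cJ_z}]$. Apply Lemma \ref{coefficient} with $z$ in place of $w$, and then Lemma \ref{groebner}. Every Schubert coefficient of $[\overline{\cJ_z}]$ is then a polynomial in $\hbar,\alpha_1,\ldots,\alpha_r$ with nonnegative coefficients. Now use Theorem \ref{isotropy} and set $\hbar=1$.
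\end{proof}

The next statement was proved in \cite{Huh16} for Grassmannians, and in \cite{LSY26} when $X(w)$ has a log resolution with finitely many $B$-orbits.

\begin{cor}\label{irred}
For every $w\in W^P$ and $0\leq k\leq\ell(w)$, the $k$-dimensional part of $\csm(X(w)^\circ)$ is the class of an irreducible subvariety of $X(w)$.
\end{cor}

\begin{proof}
Call this part $\gamma_k$. It is nonzero by Theorem \ref{main1}(1). By Theorem \ref{isotropy}, the projectivization $\PP\overline{\cI_w}\subset X(w)\times\PP(\fs)$ has class $\sum_j\gamma_jh^j$, where $h$ is the hyperplane class. It maps birationally onto $\PP(\fs)$, by Lemma \ref{zeros}. By Kleiman's theorem \cite{Kle74}, the preimage $Y$ of a general linear subspace $\PP^k\subset\PP(\fs)$ is irreducible and generically reduced of dimension $k$, and $[Y]$ pushes forward to $\gamma_k$. Since $\gamma_k\neq0$, the map $Y\to X(w)$ is generically finite onto its image. This image meets $X(w)^\circ$, and the fiber over $p\in X(w)^\circ$ is the linear space $\PP^k\cap\PP(\fs_p)$. So the map is birational onto its image.
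\end{proof}

\section{A counterexample in the Fomin-Kirillov algebra}

We construct a linear functional on $FK_{10}$ that is nonnegative on monomials and negative on $\fS_v(\theta)$. It is a signed sum of four functionals, and each of the four computes an intersection number.

\subsection{Three functionals on $FK_4$}

We abbreviate a set $\{a,b\}$ to $ab$. Put
$$c=3421,\qquad w_{13}=4312,\qquad w_{14}=3412,\qquad w_{24}=3421 .$$
For $I\in\{13,14,24\}$, define a linear functional $\varphi_I$ on $FK_4$ as follows. If $m$ has degree $3$, then $\varphi_I(m)$ is the coefficient of $w_Ic$ in $w_I*m$. In all other degrees $\varphi_I$ is zero. On monomials, $\varphi_I$ takes only the values $0$ and $1$.

The next inequality has the form of the Bell inequality of Clauser and Horne \cite{CH74}.

\begin{lem}\label{bell}
For all monomials $m,m'\in FK_4$,
$$\varphi_{13}(m)\varphi_{13}(m')+\varphi_{24}(m)\varphi_{14}(m')+\varphi_{14}(m)\varphi_{24}(m')\ \geq\ \varphi_{14}(m)\varphi_{14}(m').$$
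\end{lem}

\begin{proof}
Suppose that $\varphi_{14}(m)=1$. Read $m$ as three exchanges that turn the word $1234$ into $3421$. Then $\varphi_I(m)=1$ if and only if, at each exchange, the left letter $a$ and the right letter $b$ satisfy $w_I(a)>w_I(b)$. Call an exchange \emph{mixed} if it involves one letter from $\{1,2\}$ and one from $\{3,4\}$. For a mixed exchange, the condition does not depend on $I$.

At least two exchanges are mixed, because both $1$ and $2$ must leave the first two positions. So $m$ cannot exchange both $1$ with $2$ and $3$ with $4$. If it does not exchange $1$ with $2$, then $\varphi_{13}(m)=1$. If it does not exchange $3$ with $4$, then $\varphi_{24}(m)=1$.

Now assume that the right-hand side of the inequality is $1$. If $\varphi_{24}(m)=1$ or $\varphi_{24}(m')=1$, then the second or third term on the left is $1$. Otherwise $\varphi_{13}(m)=\varphi_{13}(m')=1$, and the first term is $1$.
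\end{proof}

Define $\QQ[t]$-linear right operators $X_1,\ldots,X_4$ on $FK_4\otimes\QQ[t_1,\ldots,t_4]$ by
\begin{equation}\label{Xi}
mX_i=m\theta_i+t_{\pi_m(i)}\,m
\end{equation}
for homogeneous $m$. Let $\delta_i$ be the operator given by the second term. Right multiplication by $[ij]$ commutes with $\delta_k$ for $k\neq i,j$, and with $\delta_i+\delta_j$. Since the $\theta_i$ commute, it follows that the $X_i$ commute.

Let $f(x_1,\ldots,x_4)$ be symmetric in $x_1,x_2$ and in $x_3,x_4$. Put
$$\langle f\rangle=\sum_{J}\frac{f(t_{j_1},t_{j_2},t_{k_1},t_{k_2})}{\prod_{j\in J,\,k\notin J}(t_j-t_k)},$$
where $J=\{j_1,j_2\}$ runs over the two-element subsets of $\{1,2,3,4\}$ and $\{k_1,k_2\}$ is its complement. This is the Gysin map for the Grassmann bundle of planes in a sum of line bundles $L_1\oplus\cdots\oplus L_4$. Here $t_i=-c_1(L_i)$, and $x_1,x_2$ and $x_3,x_4$ are the Chern roots of the duals of the tautological subbundle and quotient bundle. Write $\sigma=x_1+x_2$ and $t_I=\sum_{i\in I}t_i$. Then $\sigma-t_I$ is the class of the divisor of planes that meet $\bigoplus_{i\notin I}L_i$ nontrivially.

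\begin{lem}\label{divisor}
For such $f$ and for $I\in\{13,14,24\}$, we have $\varphi_I(1\cdot f(X))=\langle(\sigma-t_I)f\rangle$.
\end{lem}

\begin{proof}
We first show that multiplying $f$ by a symmetric polynomial $e$ multiplies both sides by $e(t)$. This is clear for the right-hand side. For the left-hand side, the map $m\mapsto w_I*m$ carries $X_i$ to the operator
$$z\longmapsto z*\theta_i+t_{w_I^{-1}z(i)}\,z$$
on $\QQ(t)[S_4]$. These operators commute, by the same argument as for the $X_i$. They are triangular with respect to length, and their joint eigenvalues are the $24$ distinct permutations of $(t_1,\ldots,t_4)$. So they are simultaneously diagonalizable, and $e$ evaluated at them is the scalar $e(t)$. If $f$ is homogeneous of degree $k$, then $\varphi_I(1\cdot f(X))$ is the part of degree $k-3$ in $t$ of the coefficient of $w_Ic$ in $w_I*(1\cdot f(X))$. The assertion follows.

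Modulo the symmetric polynomials of positive degree, the ring of all our $f$ is $H^*(Gr(2,4),\QQ)$. So it suffices to treat $\deg f\leq2$, $f=\sigma^3$ and $f=\sigma^4$. For $\deg f\leq2$ both sides vanish for degree reasons.

Let $e_1=t_1+\cdots+t_4$. We have $\langle\sigma^3\rangle=0$ and $\langle\sigma^4\rangle=2$. Also $\langle\sigma^5\rangle=5e_1$, because it is a symmetric linear form which increases by $10\langle\sigma^4\rangle=20$ when every $t_i$ increases by $1$. The right-hand sides for $\sigma^3$ and $\sigma^4$ are therefore $2$ and $5e_1-2t_I$.

On the left,
$$m(X_1+X_2)=m\big([13]+[14]+[23]+[24]\big)+(t_{\pi_m(1)}+t_{\pi_m(2)})\,m .$$
Exactly four words of length three in these four generators have $S_4$-degree $c$. The table lists them, together with the sets $\{\pi(1),\pi(2)\}$, where $\pi$ runs over the degrees of their prefixes.
$$\begin{array}{c|c|ccc}
m&\text{sets}&\varphi_{13}(m)&\varphi_{14}(m)&\varphi_{24}(m)\\ \hline
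{[13][23][24]}&12,\ 23,\ 13,\ 34&0&1&1\\
{[14][13][23]}&12,\ 24,\ 23,\ 34&1&1&0\\
{[23][24][14]}&12,\ 13,\ 14,\ 34&0&0&1\\
{[24][14][13]}&12,\ 14,\ 24,\ 34&1&0&0
\end{array}$$
For $f=\sigma^3$, the left-hand side is the number of rows with $\varphi_I(m)=1$, which is $2$. For $f=\sigma^4$, it is the sum of $t_J$ over the eight sets $J$ in those two rows. In each case this sum is $3e_1+2(e_1-t_I)=5e_1-2t_I$.
\end{proof}

\subsection{A representation of $FK_{10}$}

Consider two set partitions of $\{1,\ldots,10\}$:
\begin{align*}
\text{blocks:}&\quad\{1\},\ \{2,3,4,5\},\ \{6,7,8,9\},\ \{10\};\\
\text{colors:}&\quad\{2,6\},\ \{3,8\},\ \{4,7\},\ \{1,5,9,10\}.
\end{align*}
By \eqref{restrict}, the blocks give a homomorphism $FK_{10}\to FK_4\otimes FK_4$. Its target is graded by the subgroup of $S_{10}$ preserving each block. The colors, together with the Bruhat action in each factor, make
$$\mathcal N=\QQ[S_2]\otimes\QQ[S_2]\otimes\QQ[S_2]\otimes\QQ[S_4]$$
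a right $FK_{10}$-module. Define right operators on $\mathcal M=(FK_4\otimes FK_4)\otimes\mathcal N$ by
$$(m\otimes\nu)A_{ij}=m[ij]\otimes\nu,\qquad (m\otimes\nu)B_{ij}=m\otimes\nu\cdot[\pi_m(i)\,\pi_m(j)].$$
The next lemma is an instance of the twisted coproduct of Fomin and Procesi \cite{FP00}.

\begin{lem}\label{module}
The assignment $[ij]\mapsto A_{ij}+B_{ij}$ makes $\mathcal M$ a right $FK_{10}$-module.
\end{lem}

\begin{proof}
The $A_{ij}$ satisfy the defining relations, and so do the $B_{ij}$. Moreover, $A_{ij}B_{kl}=B_{s(k)s(l)}A_{ij}$ for $s=s_{ij}$. In particular $A_{ij}$ commutes with $B_{kl}$ when the four indices are distinct, which gives the commutation relation. The mixed terms in the other two relations are
$$A_{ij}B_{ij}+B_{ij}A_{ij}=(B_{ji}+B_{ij})A_{ij}=0$$
and the three cyclic shifts of $A_{ij}B_{jk}+B_{ki}A_{ij}=(B_{ik}+B_{ki})A_{ij}=0$.
\end{proof}

Let $\nu_0=21\otimes21\otimes21\otimes2413\in\mathcal N$, and let $\varepsilon:\mathcal N\to\QQ$ be the coefficient of the identity. For $\xi\in FK_{10}$ define
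$$\Phi_{I,J}(\xi)=(\varphi_I\otimes\varphi_J\otimes\varepsilon)\big((1\otimes1\otimes\nu_0)\,\xi\big),$$
and put
$$\Phi=\Phi_{13,13}+\Phi_{24,14}+\Phi_{14,24}-\Phi_{14,14}.$$

\begin{lem}\label{nonneg}
We have $\Phi(\xi)\geq0$ for every monomial $\xi\in FK_{10}$.
\end{lem}

\begin{proof}
Let $i<j$, and let $\pi$ preserve each block. If $i$ and $j$ lie in the same block, then $\pi(i)$ and $\pi(j)$ have different colors, so $[\pi(i)\,\pi(j)]$ acts on $\mathcal N$ by zero. If they lie in different blocks, then $\pi(i)<\pi(j)$, because the blocks are intervals. Hence $(1\otimes1\otimes\nu_0)\xi$ is a sum of terms $m\otimes m'\otimes\nu$, where $m$ and $m'$ are monomials and $\nu$ is a tensor product of permutations. Apply Lemma \ref{bell} to each term.
\end{proof}

\subsection{Four intersection numbers}

Let $V=V_1\oplus\cdots\oplus V_5$, where each $V_i$ has dimension $2$. Let $\mathcal B$ be the variety of tuples consisting of lines $l_i\subset V_i$ for $i=1,2,3$ and a complete flag
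$$Q_1\subset Q_2\subset Q_3\subset V_4\oplus V_5\qquad\text{with}\qquad Q_1\subset V_4\subset Q_3 .$$
Then $\mathcal B=(\PP^1)^3\times X(2413)$ is smooth of dimension $6$. Define line bundles $L_1,\ldots,L_{10}$ on $\mathcal B$ to be, in this order,
$$Q_1;\quad l_1,\ l_2,\ l_3,\ Q_2/Q_1;\quad V_1/l_1,\ V_3/l_3,\ V_2/l_2,\ Q_3/Q_2;\quad (V_4\oplus V_5)/Q_3 .$$
The semicolons separate the blocks. The bundles of one color are the successive tautological quotients on one factor of $\mathcal B$. Put
$$F_1=Q_1,\qquad F_5=l_1\oplus l_2\oplus l_3\oplus Q_2,\qquad F_9=V_1\oplus V_2\oplus V_3\oplus Q_3 .$$
Then $F_5/F_1=L_2\oplus\cdots\oplus L_5$ and $F_9/F_5=L_6\oplus\cdots\oplus L_9$.

We say that two subspaces \emph{meet} if their intersection is nonzero. Let $Z_{I,J}$ be the variety of points of $\mathcal B$ together with subspaces $F_3$ and $F_7$, of dimensions $3$ and $7$, such that $F_1\subset F_3\subset F_5\subset F_7\subset F_9$ and
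$$F_3/F_1\ \text{ meets }\ \bigoplus_{i\notin I}L_{1+i},\qquad F_7/F_5\ \text{ meets }\ \bigoplus_{j\notin J}L_{5+j}.$$
Here $i$ and $j$ range over $\{1,2,3,4\}$. This is an irreducible subvariety of the partial flag variety $Fl(1,3,5,7,9;V)$, of dimension $6+3+3=12$.

Let $v=1\,6\,7\,2\,3\,8\,9\,4\,5\,10$. It has length $12$, its descents are $3$ and $7$, and its essential set consists of $(3,5)$ and $(7,5)$, with ranks $1$ and $3$. By \cite{Ful92}, $\fS_v(x)$ is therefore the class of the Schubert variety
$$\Omega_\Lambda=\{F_\bullet\mid\dim(F_3\cap\Lambda)\geq2,\ \dim(F_7\cap\Lambda)\geq4\},$$
where $\Lambda\subset V$ is any subspace of dimension $5$.

\begin{lem}\label{count}
For general $\Lambda$, the set $Z_{I,J}\cap\Omega_\Lambda$ is finite, and it has $\Phi_{I,J}(\fS_v(\theta))$ points.
\end{lem}

\begin{proof}
Let $t_a$ be the operator by which $\theta_a$ acts on $\mathcal N$. These operators commute. On $\mathcal M$ we have
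$$(m\otimes\nu)\theta_i=m\theta_i\otimes\nu+m\otimes\nu\,t_{\pi_m(i)}.$$
So $\theta_1$ and $\theta_{10}$ act as $t_1$ and $t_{10}$. The elements $\theta_2,\ldots,\theta_5$ act as the operators \eqref{Xi} on the first copy of $FK_4$, with parameters $t_2,\ldots,t_5$. Likewise $\theta_6,\ldots,\theta_9$ act on the second copy, with parameters $t_6,\ldots,t_9$.

The polynomial $\fS_v$ is symmetric in each of the pairs $(x_2,x_3)$, $(x_4,x_5)$, $(x_6,x_7)$ and $(x_8,x_9)$. Applying Lemma \ref{divisor} to both copies gives $\Phi_{I,J}(\fS_v(\theta))=\varepsilon(\nu_0\,g(t))$, where $g$ is the polynomial that expresses the pushforward of $\fS_v(x)\cap[Z_{I,J}]$ to $\mathcal B$ in terms of the classes $-c_1(L_a)$. By \eqref{monk}, applied to each color,
$$\Phi_{I,J}(\fS_v(\theta))=\int_{\mathcal B}g\big(-c_1(L_1),\ldots,-c_1(L_{10})\big)=\int_{Z_{I,J}}\fS_v(x).$$
Kleiman's transversality theorem \cite{Kle74} completes the proof.
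\end{proof}

The pattern of vanishing in the next lemma is that of Hardy's paradox \cite{Har93}.

\begin{lem}\label{hardy}
For general $\Lambda$, the variety $\Omega_\Lambda$ is disjoint from $Z_{13,13}$, $Z_{24,14}$ and $Z_{14,24}$, but it intersects $Z_{14,14}$.
\end{lem}

\begin{proof}
Fix $i$, and let $H\neq H'$ each be the sum of two of the planes $V_j$ with $j\neq i$. A general $\Lambda$ has the following property.
\begin{equation}\label{generic}
\text{There is no line }l\subset V_i\text{ such that }\Lambda\text{ meets both }l\oplus H\text{ and }l\oplus H'.
\end{equation}
Indeed, for fixed $l$ the two conditions define distinct irreducible divisors in $Gr(5,V)$. Their intersection has codimension $2$, while $l$ varies in a curve. We also assume that $\Lambda\cap V_4=0$.

Consider a point of $Z_{I,J}\cap\Omega_\Lambda$. Let $M_I\subset F_5$ be the preimage of $\bigoplus_{i\notin I}L_{1+i}$, and let $N_J\subset F_9$ be the preimage of $\bigoplus_{j\notin J}L_{5+j}$. Explicitly,
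\begin{align*}
M_{13}&=l_2\oplus Q_2,& N_{13}&=l_1\oplus l_2\oplus V_3\oplus Q_3,\\
M_{24}&=l_1\oplus l_3\oplus Q_1,& N_{14}&=l_1\oplus V_2\oplus V_3\oplus Q_2,\\
M_{14}&=l_2\oplus l_3\oplus Q_1,& N_{24}&=V_1\oplus V_2\oplus l_3\oplus Q_2 .
\end{align*}
We have $\dim(F_3\cap M_I)\geq2$ and $\dim(F_3\cap\Lambda)\geq2$, so $\Lambda$ meets $M_I$. We have $\dim(F_7\cap N_J)\geq6$ and $\dim(F_7\cap\Lambda)\geq4$, so $\dim(\Lambda\cap N_J)\geq3$. Since $\dim N_J=7$, it follows that $\Lambda$ meets every $5$-dimensional subspace of $N_J$. Using $Q_1\subset V_4\subset Q_3$, we find that $\Lambda$ meets both spaces in the relevant row below.
$$\begin{array}{c|c|c}
(I,J)&\text{a space containing }M_I&\text{a subspace of }N_J\\ \hline
(13,13)&l_2\oplus V_4\oplus V_5&l_2\oplus V_3\oplus V_4\\
(24,14)&l_1\oplus V_3\oplus V_4&l_1\oplus V_2\oplus V_3\\
(14,24)&l_3\oplus V_2\oplus V_4&l_3\oplus V_1\oplus V_2
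\end{array}$$
Each row contradicts \eqref{generic}, so these three intersections are empty.

It remains to construct a point of $Z_{14,14}\cap\Omega_\Lambda$. Choose nonzero vectors
$$a\in\Lambda\cap(V_2\oplus V_3\oplus V_4),\qquad b\in\Lambda\cap(V_1\oplus V_2\oplus V_3).$$
Choose lines $l_i\subset V_i$ and $Q_1\subset V_4$ such that $a\in l_2\oplus l_3\oplus Q_1$ and $b\in l_1\oplus V_2\oplus V_3$. The space $\Lambda\cap(l_1\oplus l_2\oplus l_3\oplus V_4\oplus V_5)$ has dimension at least $2$, so it contains a vector $a'$ independent of $a$. Choose $Q_2\supset Q_1$ containing the component of $a'$ in $V_4\oplus V_5$, and choose $Q_3\supset Q_2+V_4$. This gives a point of $\mathcal B$ with $a,a'\in F_5$ and $b\in F_9$.

Choose $F_3\subset F_5$ containing $Q_1$, $a$ and $a'$. Since $F_9$ is a hyperplane, there is a $4$-dimensional subspace $\Lambda'\subset\Lambda\cap F_9$ containing $a$, $a'$ and $b$. Then $\dim(F_5+\Lambda')\leq7$, so we can choose $F_7$ between $F_5+\Lambda'$ and $F_9$. The resulting flag lies in $\Omega_\Lambda$.

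The vector $a$ lies in $F_3\cap M_{14}$, and $a\notin F_1$ because $\Lambda\cap V_4=0$. The vector $b$ lies in $F_7\cap N_{14}$. If $b$ were in $F_5$, then $\Lambda$ would meet both $l_2\oplus V_1\oplus V_3$ and $l_2\oplus V_3\oplus V_4$, contrary to \eqref{generic}. So $b\notin F_5$, and the flag lies in $Z_{14,14}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
By Lemmas \ref{count} and \ref{hardy},
$$\Phi(\fS_v(\theta))=-\Phi_{14,14}(\fS_v(\theta))<0 .$$
By Lemma \ref{nonneg}, $\fS_v(\theta)$ is therefore not a nonnegative combination of monomials in $FK_{10}$. For $n>10$, use the homomorphism $FK_n\to FK_{10}$ that kills every $[ij]$ with $j>10$. It sends $\fS_v(\theta)$ to $\fS_v(\theta)$, and it sends each monomial to a monomial or to zero.
\end{proof}

\section{Concluding remarks}

Lee \cite{Lee16} derived two further statements from Conjecture \ref{fkconj}. One is that every coefficient of $w*\fS_v(\theta)$ is nonnegative. The other is that $c(w;v)\geq\sum_up^w_{u,v}$, where the $p^w_{u,v}$ are the ordinary Schubert structure constants. They are closely related to Kumar's positivity conjecture for CSM classes of Richardson cells \cite{Kum22,FGX22}. We neither prove nor disprove these statements. Theorem \ref{main3} shows that they cannot be obtained in general from Conjecture \ref{fkconj}.

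We do not know whether $10$ is the smallest $n$ for which Conjecture \ref{fkconj} fails. Our permutation has two descents, so the case of Schur polynomials is also not decided here.

Finally, each initial ideal of $C(w,v)\cap\fn$ yields an expansion of the form in Theorem \ref{main1}(1). An explicit description of one such ideal would give a positive combinatorial rule for $c_T(w;v)$.

\end{document}
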